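# The largest product-free subsets of finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite simple classical group over $\mathbb F_q$ whose natural module has $N$ elements. We prove that every product-free subset of $G$ has density at most $q^{O(1)}N^{-1/2}$. For each fixed $q$, this determines the maximum density up to a constant factor. For $\mathrm{PSL}_n(q)$ with $n$ even and large, the maximum is $q^{1-n/2}$ up to absolute constants, uniformly in $q$. The matching construction also shows that the exponent $1/3$ in Gowers's bound for quasirandom groups is optimal. The main tool is the theta rank of a character.

## 1. Introduction

A subset $A$ of a group is *product-free* if $ab=c$ has no solution in $A$. Babai and Sós [BS] asked for the largest density $\operatorname{pf}(G)$ of such a set in a finite group $G$. Let $m(G)$ be the least index of a proper subgroup, and $d(G)$ the least degree of a nontrivial complex representation. Kedlaya [Ke1] and Gowers [Go] proved, respectively, the two inequalities
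$$c\,m(G)^{-1/2}\le \operatorname{pf}(G)\le d(G)^{-1/3}. \tag{1}$$
Kedlaya [Ke2, §6] raised the problem of closing this gap. Gowers's bound also holds for three different sets, and Kedlaya asked whether it can be sharpened when the sets coincide.

For alternating groups, Eberhard [Eb] closed the gap up to logarithms, and Keevash, Lifshitz and Minzer [KLM] found the extremal sets in large degree.

For classical groups, (1) is, to my knowledge, the best bound previously available. Up to factors $q^{O(1)}$, its lower bound is $N^{-1/2}$. Its upper bound is $N^{-1/6}$ for unitary groups and odd-characteristic symplectic groups, and $N^{-1/3}$ for the other families. Evra, Kindler and Lifshitz [EKL, Corollary 1.8] proved a structural result: dense product-free sets in $\mathrm{SL}_n(q)$ correlate with cosets of stabilisers of vectors and covectors.

**Theorem 1.** *There are absolute constants $c,C>0$ such that every finite simple classical group $G$ over $\mathbb F_q$, with natural module of cardinality $N$, satisfies*
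$$cN^{-1/2}\le \operatorname{pf}(G)\le q^{C}N^{-1/2}.$$

The upper bound is new. The lower bound follows from (1), since $m(G)\le N$. Thus, over each fixed field, Kedlaya's construction is optimal up to a constant factor in every classical family.

**Theorem 2.** *There is an absolute constant $n_0$ such that, for every prime power $q$:*

*(a) $\operatorname{pf}(\mathrm{PSL}_n(q))\ge \frac1{48}\,q^{1-n/2}$ for all even $n\ge4$;*

*(b) $\operatorname{pf}(\mathrm{PSL}_n(q))\le 20000\,q^{1-n/2}$ for all $n\ge n_0$.*

Part (a) improves Kedlaya's lower bound by a factor of order $\sqrt q$. Since $d(\mathrm{PSL}_4(q))\ge q^3-1$ by [LS], it also settles the question about sharpening Gowers's exponent in general.

**Corollary 3.** *We have $\frac1{48q}\le\operatorname{pf}(\mathrm{PSL}_4(q))\le \frac2q$. In particular, the exponent $1/3$ in (1) cannot be increased.*

We do not determine the exact power of $q$ in the remaining families. For $\mathrm{PSL}_n(q)$ with $n$ large and odd, a factor $\sqrt q$ remains. Theorem 1 gives no information about groups of small rank such as $\mathrm{PSL}_2(q)$.

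**Method and credit.** The theta rank of a character records the first tensor power of Weil representations in which it occurs. The key idea comes from Gurevich–Howe [GH] and Pan [Pan]: small theta rank corresponds to small matrix rank among the characters of an abelian Siegel unipotent radical. We use this in $G$ to control degrees and restrictions. We use it again in the doubled space $V\oplus V$, to turn matrix coefficients into functions of small Fourier rank on a space of matrices. There an inequality from [EKL] applies.

According to [ElKL], Evra, Kindler, Lifshitz and Lindzey have transferred hypercontractivity to all classical groups. I have not seen their manuscript and claim no priority for such a transfer. Section 4 proves the version needed here.

The overall strategy of separating structure from randomness follows [Eb, KLM]. The greedy decompositions resemble the spread approximations of [KZ].

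## 2. The construction

*Proof of Theorem 2(a).* Write $n=2k$. Fix a projective point $x$ and a subspace $W\supset x$ of vector dimension $k+1$. There are $M=(q^k-1)/(q-1)\ge3$ projective lines through $x$ in $W$. Choose $\lfloor M/2\rfloor$ of them, and let $I$ be their union with $x$ removed. Put
$$A=\{g:\ gx\in I,\ gI\cap I=\varnothing\}.$$
If $a,b\in A$, then $abx\in aI$, so $abx\notin I$. Hence $A$ is product-free. Sets of this shape are due to Kedlaya; what is new is the choice of $I$ as a cone.

We have $|I|=q\lfloor M/2\rfloor\ge q^k/3$, so $\Pr(gx\in I)\ge q^{1-k}/6$.

Condition on a value $gx\in I$. Then $g^{-1}W/x$ is a uniformly random $k$-dimensional subspace of a $(2k-1)$-dimensional space. There are at most $4q^{k(k-1)}$ such subspaces. Exactly $q^{(k-1)^2}$ of them meet $W/x$ in precisely a prescribed one-dimensional subspace.

At least $q^{k-1}/2$ lines were not chosen. So with conditional probability at least $1/8$, the intersection $g^{-1}W\cap W$ is an unchosen line. In that event $g^{-1}I\cap I=\varnothing$. ∎

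## 3. Preliminaries

From now on $n$ exceeds a large absolute constant. "Bounded" means bounded by an absolute constant. We write $X\lesssim Y$ if $X\le q^{C}Y$ for an absolute constant $C$. Norms and inner products use uniform probability measures, and a subscript indicates the underlying set. Density in $G$ is denoted by $\mu$.

### 3.1 The groups

Let $V=\mathbb F_Q^n$ and $N=|V|$, where $Q=q^2$ in the unitary case and $Q=q$ otherwise. We consider five types.

- **(SL)** $G=\mathrm{SL}(V)$ and $\Gamma=\mathrm{GL}(V)$.
- **(SU)** $G=\mathrm{SU}(V)$ and $\Gamma=\mathrm{GU}(V)$.
- **(Sp)** $q$ is odd and $G=\Gamma=\mathrm{Sp}(V)$.
- **(Ω)** $G=\Omega(V)$ and $\Gamma=\mathrm O(V)$, for a quadratic form with nondegenerate polar form.
- **(Sp′)** $q$ is even, $V$ is as in (Ω), and $G\cong\mathrm{Sp}_{n-2}(q)$ is the stabiliser in $\Omega(V)$ of a nonsingular vector $e$.

Every simple classical group of large rank is a quotient of one of these. Product-free sets lift from quotients, and the upper bound in Theorem 1 is trivial in bounded rank. It therefore suffices to treat these groups.

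We call the last four types *formed* and denote their sesquilinear form by $(\cdot,\cdot)$. The *norm* of $v$ is the value of the quadratic form if there is one, and $(v,v)$ otherwise. It takes $s$ values, where $s=1$ in type (Sp) and $s=q$ otherwise. Put $W_0=\langle e\rangle$ in type (Sp′) and $W_0=0$ otherwise.

A *point* is a vector outside $W_0$. In type (SL), nonzero covectors also count as points. Two points of the same kind are *parallel*, written $x\parallel x'$, if they are proportional modulo $W_0$. Parallel points have the same stabiliser. A *dictator* is a nonempty set $z=\{g:gx=y\}$, where $x$ and $y$ are points, called its *source* and *target*.

A *standard subgroup of codimension $t$* is defined as follows.

- In a formed type, it is the pointwise stabiliser of a nondegenerate $t$-dimensional subspace $W\supseteq W_0$.
- In type (SL), it is $\mathrm{SL}(V')$ acting trivially on $W$, where $V=W\oplus V'$ and $\dim W=t$.

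Such a subgroup belongs to one of the first four types, in dimension $n-t$. Its own standard subgroups are standard in $G$. We call its cosets *standard cosets*.

We use the following standard geometric facts.

**(G1)** In a formed type, let $W\supseteq W_0$ have bounded dimension. Every injective isometry $W\to V$ fixing $W_0$ pointwise is induced by an element of $G$, by Witt's theorem. The number of vectors with prescribed norm and prescribed inner products with $W$ is $N/(s|W|)+O(N^{1/2})$, by Gauss sums. Consequently the pointwise stabiliser of $W$ has $(1+s)|W|$ orbits on $V$.

**(G2)** For bounded $j$, a $j$-tuple of vectors independent modulo $W_0$ has an orbit of size $\gtrsim N^j$. Every pair of nonparallel points has an orbit of size $\gtrsim N^2$. The group $G$ and its standard subgroups of bounded codimension have $\lesssim1$ orbits on $V^3$.

**(G3)** The stabiliser of $t$ points contains a standard subgroup of codimension at most $2t$, or at most $2t+2$ in type (Sp′).

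**(G4)** A point stabiliser $H$ is perfect, and $H/O_p(H)$ is quasisimple, where $p$ is the characteristic. Hence $H$ is the normal closure of any standard subgroup of bounded codimension that it contains.

### 3.2 Fourier analysis

For an irreducible unitary representation $\rho$, let $\mathcal M_\rho$ be the span of its matrix coefficients. Let $P_\rho$ be the orthogonal projection onto $\mathcal M_\rho$. For a set $\mathcal S$ of irreducibles, put $P_{\mathcal S}=\sum_{\rho\in\mathcal S}P_\rho$.

With $\hat f(\rho)=\mathbb E_g f(g)\overline{\rho(g)}$, we have $\|P_\rho f\|^2=\rho(1)\|\hat f(\rho)\|_{HS}^2$. Moreover,
$$J(f_1,f_2,f_3):=\mathbb E_{a,b}f_1(a)f_2(b)\overline{f_3(ab)}=\sum_\rho J_\rho,\qquad J_\rho=\rho(1)\operatorname{tr}\big(\hat f_1(\rho)\hat f_2(\rho)\hat f_3(\rho)^*\big).$$
For $\{i,j,k\}=\{1,2,3\}$,
$$|J_\rho|\le\|\hat f_i(\rho)\|_{op}\|P_\rho f_j\|\|P_\rho f_k\|\le\rho(1)^{-1/2}\prod_{l=1}^3\|P_\rho f_l\|. \tag{2}$$

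For a coset $C=hK$, let $u_C$ be its indicator divided by its density. We identify functions on $C$ with functions on $K$ by translation.

**Lemma 4.** *Let $K\le H$ be finite groups, $C=hK$, and $\rho\in\operatorname{Irr}H$. Let $\mathcal S\subseteq\operatorname{Irr}K$, and suppose that every member of $\mathcal S$ occurring in $\rho|_K$ has degree at least $d$. Then, for $\varphi\in L^2(C)$ and $F\in\mathcal M_\rho$,*
$$\|P_\rho(u_CP_{\mathcal S}\varphi)\|_H\le\frac{\rho(1)}d\|\varphi\|_C,\qquad \|P_{\mathcal S}(F|_C)\|_C\le\frac{\rho(1)}d\|F\|_H.$$

*Proof.* The square of the first norm is $\rho(1)\sum_{\sigma\in\mathcal S}m_\sigma\|\hat\varphi(\sigma)\|_{HS}^2$, where $m_\sigma\le\rho(1)/\sigma(1)$ is the multiplicity of $\sigma$ in $\rho|_K$. Plancherel on $K$ gives the first inequality. The second is its adjoint. ∎

### 3.3 Theta rank

Let $\tau(g)=|\operatorname{Fix}_V(g)|$ be the character of $\mathbb C[V]$. Define *basic characters* as follows.

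- In types (SL), (Ω) and (Sp′), take $\tau$, with weight 2.
- In type (SU), take the Weil character $(-1)^n(-q)^{\dim\operatorname{Fix}g}$, with weight 1.
- In type (Sp), take the two Weil characters $\omega,\omega^*$ of degree $N^{1/2}$, each with weight 1.

A *theta character of weight $k$* is a product $\Theta$ of basic characters of total weight $k$. By [Ge] and [GLT2, Proposition 3.1],
$$\Theta(1)=N^{k/2},\qquad |\Theta|^2=\tau^k,$$
and $\overline\Theta$ is again a theta character of weight $k$. In the first four types, $\Theta$ and these identities extend to $\Gamma$. On a standard subgroup, $\Theta$ restricts to a multiple of a theta character of the same weight.

The *rank* of $\rho\in\operatorname{Irr}G$ is the least weight of a theta character containing it. In type (Sp) this is the theta rank of [Pan]. Odd ranks occur only in types (SU) and (Sp).

**Lemma 5.** *If $\rho$ has rank $k\le3$, then $N^{k/2}\lesssim\rho(1)\le N^{k/2}$. If $\rho$ has rank at least 4, then $\rho(1)\ge N^{7/4}$.*

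*Proof.* The upper bound is clear. The lower bounds follow from published results.

*Types (SL) and (SU).* Let $j$ be the least exponent for which $\rho$ occurs in the $j$th power of the basic character. By [GLT1, Theorem 1.2], $\rho(1)\ge q^{j(n-j)}/(2q+2)$, and $\rho(1)\ge\frac23q^{n^2/4-3}$ if $j\ge n/2$. These give the claim.

*Type (Sp).* Write $n=2m$. By [GLT2, Theorem 1.5 and Lemma 3.4], we have $k\le2m+1$ and $\rho(1)\ge q^{mj-j(j+1)/2}$, where $j=\lfloor(k+2)/3\rfloor$. So $k$ is bounded if $\rho(1)<N^2$.

Pan [Pan, §1.4] proved that theta rank equals $U$-rank whenever the theta rank is at most $m$. Thus the restriction of $\rho$ to the Siegel unipotent radical contains a character given by a symmetric matrix of rank $k$. It contains the whole $\mathrm{GL}_m(q)$-orbit of that character, so $\rho(1)\ge q^{k(m-k)}$.

*Types (Ω) and (Sp′).* All nontrivial degrees are $\gtrsim N$ by [LS]. It remains to see that characters of degree below $N^{7/4}$ occur in $\tau$. For type (Ω), this is contained in the classification of small characters in [Ng] and [LOST, §5].

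For type (Sp′), put $d=\dim\operatorname{Fix}_{e^\perp/\langle e\rangle}(g)$. By [GT, Theorem 6.1], characters of degree below $N^{7/4}$ occur in $\tau_0(g)=q^d$ or $\zeta_0(g)=(-q)^d$.

If $v\in e^\perp$ and $gv=v+\lambda e$, comparing norms gives $\lambda=0$. So $\dim\operatorname{Fix}_V g$ is $d+1$ or $d+2$. It is even because $g\in\Omega(V)$. Therefore
$$\tau=\tfrac{q^2+q}2\,\tau_0+\tfrac{q^2-q}2\,\zeta_0,$$
which completes the proof. ∎

**Lemma 6.** *There are $\lesssim1$ irreducibles of rank at most 3. Let $\rho$ be one of them, and let $K$ be standard of bounded codimension.*

*(a) The restriction $\rho|_K$ has $\lesssim1$ constituents, counted with multiplicity.*

*(b) If $\rho$ has odd rank, every constituent of $\rho|_K$ has rank 1 or 3.*

*(c) If $\rho$ has rank 2, every nontrivial constituent of $\rho|_K$ has rank 2. The trivial character occurs only if $\rho\subset\tau$.*

*(d) All nontrivial constituents of $\tau$ have rank 2.*

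*Proof.* The counting assertions follow from $\langle\Theta,\Theta\rangle=\langle\tau^k,1\rangle\lesssim1$, which holds on both $G$ and $K$ by (G2).

We claim that a theta character of odd weight $k\le5$ has no trivial constituent. After restricting to a standard subgroup, we may assume that $V$ is split of dimension $2m$. In the Schrödinger model [Ge], the representation acts on functions on $E^m$, where $E$ is a nondegenerate quadratic or Hermitian space of dimension $k$.

A function $\phi$ fixed by the Siegel radical is supported on tuples with zero Gram matrix. There are $\lesssim Q^{m(k-1)/2}$ such tuples. A Weyl element acts as a multiple of the Fourier transform. So a nonzero invariant $\phi$ would violate the uncertainty principle $|\operatorname{supp}\phi||\operatorname{supp}\hat\phi|\ge Q^{mk}$. This proves the claim.

It follows that theta characters of weights at most 3 and of opposite parity are orthogonal. This gives (b), (d) and the first part of (c).

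The only theta character of weight 2 other than $\tau$ is $\omega\overline{\omega^*}$, in type (Sp) [GLT2, Proposition 3.1]. It has no $K$-invariants, because the two Weil characters of $K$ have no common constituent. ∎

## 4. A level inequality

Say that a function $F$ *has rank at most 3* if it lies in the sum of the spaces $\mathcal M_\rho$ with $\rho$ of rank at most 3.

The additive characters of $\operatorname{End}V$ are $M\mapsto\psi(\operatorname{tr}XM)$, for a fixed nontrivial character $\psi$ of $\mathbb F_Q$. Write $\phi^{=d}$ and $\phi^{\le d}$ for the parts of a Fourier expansion with $\operatorname{rank}X=d$ and $\operatorname{rank}X\le d$. A *$d$-restriction* is a coset of
$$\{M:MV_1=0,\ MV\subseteq V_2\},\qquad \dim V_1+\operatorname{codim}V_2=d.$$

**Theorem** ([EKL, Theorem 1.14]). *Let $\phi:\operatorname{End}V\to\{0,1\}$ have mean at most $\varepsilon$ on every $d$-restriction, and let $\ell$ be a power of 2. Then*
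$$\|\phi^{=d}\|^2\le Q^{460d^2\ell}\,\mathbb E[\phi]\,\varepsilon^{1-2/\ell}.$$

Take $\ell=512$. Suppose that a set $\mathcal B$ has density at most $\varepsilon$ on all $d$-restrictions with $d\le6$. Every complex function with $|\phi|\le1_{\mathcal B}$ then satisfies
$$\|\phi^{\le6}\|\lesssim\varepsilon^{1-1/512}. \tag{3}$$
Indeed, the positive and negative parts of $\operatorname{Re}\phi$ and $\operatorname{Im}\phi$ are averages of indicators of subsets of $\mathcal B$.

**Proposition 7.** *Let $G$ be of one of the first four types. Suppose that $B\subseteq G$ has density at most $\delta$ in every standard coset of codimension at most 24. If $F$ has rank at most 3, then*
$$|\mathbb E\,1_BF|\lesssim\delta^{1-1/512}\|F\|.$$

*Proof.* By Lemma 6, we may assume that $F\in\mathcal M_\rho$, where $\rho$ occurs in a theta character $\Theta$ of weight $k\le3$.

**Step 1: many elements fix no nonzero vector.** Let $p_j$ be the proportion of $g\in\Gamma$ with $\dim\operatorname{Fix}g=j$. Since $\Gamma$ has at most $q+1$ orbits on $V$, we have $\sum_jp_jQ^j\le q+1$. Hence $p_0+p_1+p_2\ge1/2$.

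Let $r:x\mapsto x+\xi(x)v$ be a random transvection in types (SL) and (Sp), and a random reflection or quasi-reflection in the other two types. If $v\notin\operatorname{im}(g^{-1}-1)$ and $\xi|_{\operatorname{Fix}g}\ne0$, then $\operatorname{Fix}(gr)$ is a hyperplane of $\operatorname{Fix}g$. When $\operatorname{Fix}g\ne0$, this happens with probability at least $1/5$. In formed types, both conditions just say that $v\notin(\operatorname{Fix}g)^\perp$.

Thus $p_{j-1}\ge p_j/5$, and so $p_0\ge1/62$. Fix a coset $\gamma G\subseteq\Gamma$ containing $\gtrsim|\Gamma|$ elements with no nonzero fixed vector.

**Step 2: doubling.** In a formed type, give $V\oplus V$ the difference of the two forms, and let $\Lambda$ be the set of its totally singular $n$-dimensional subspaces. In type (SL), let $\Lambda$ be the set of all $n$-dimensional subspaces. The graphs of elements of $\Gamma$ belong to $\Lambda$.

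In types (SU), (Sp) and (Ω), respectively, $|\Lambda|$ equals
$$\prod_{i=1}^n(q^{2i-1}+1),\qquad\prod_{i=1}^n(q^i+1),\qquad\prod_{i=0}^{n-1}(q^i+1).$$
In type (SL) it is a Gaussian binomial coefficient. These formulas show that $|\Lambda|\lesssim|\Gamma|$. They also show that a given subspace of bounded dimension $j$ lies in a proportion $\lesssim N^{-j}$ of the members of $\Lambda$.

Let $\mathcal E\subseteq L^2(\Lambda)$ be spanned by the functions $L\mapsto1[Z\subseteq L]$ with $\dim Z\le3$.

*Claim.* Every $F'$ in the coefficient space of $\tau^k$ has an extension $\tilde F\in\mathcal E$ satisfying
$$\tilde F(\operatorname{graph}\gamma h)=F'(h)\quad(h\in G),\qquad\|\tilde F\|_\Lambda\lesssim\|F'\|.$$

The restriction map $\mathcal E\to L^2(G)$ is $G\times G$-equivariant. So is the minimum-norm extension map on its image. The spaces $\mathcal M_\sigma$ are pairwise nonisomorphic irreducible $G\times G$-modules. By Schur's lemma, it suffices to extend one nonzero function in each $\mathcal M_\sigma$ with $\sigma\subset\tau^k$. This reduction follows the use of juntas in [EKL].

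Such a $\sigma$ has a nonzero vector fixed by the pointwise stabiliser of some subspace $W$ of dimension $d\le3$. We may therefore take $F'(h)=a(\gamma h|_W)$ for some function $a$. Define
$$\tilde F(L)=\sum_\iota a(\iota)\,1[\operatorname{graph}\iota\subseteq L],$$
where $\iota$ runs over the at most $N^d$ restrictions $\gamma h|_W$.

For a given $L$, at most $|L\cap(0\oplus V)|^d$ terms contribute. By Cauchy–Schwarz,
$$\|\tilde F\|_\Lambda^2\le\sum_\iota|a(\iota)|^2\sum_{v_1,\dots,v_d\in V}\Pr_L\big[\operatorname{graph}\iota+(0\oplus\langle v_1,\dots,v_d\rangle)\subseteq L\big].$$
There are $\lesssim N^j$ tuples spanning a space of dimension $j$, and each has probability $\lesssim N^{-d-j}$. The right side is therefore $\lesssim N^{-d}\sum|a(\iota)|^2\le\|F'\|^2$. This proves the claim.

**Step 3: the Cayley chart.** For $T\in\operatorname{End}V$, put $L_T=\{(Tx,Tx-x):x\in V\}$, and let $\mathcal T=\{T:L_T\in\Lambda\}$. The map $T\mapsto L_T$ is injective. If $T$ is invertible, then $L_T$ is the graph of $c(T)=1-T^{-1}$.

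Let $\mathcal T^\circ$ consist of the invertible $T$ with $c(T)\in\gamma G$. On $\mathcal T^\circ$, put $\pi(T)=\gamma^{-1}c(T)\in G$. By Steps 1 and 2,
$$|\mathcal T^\circ|\le|\mathcal T|\le|\Lambda|\lesssim|\mathcal T^\circ|. \tag{4}$$

In type (SL), $\mathcal T=\operatorname{End}V$, and we put $T(M)=M$.

In a formed type, $\mathcal T$ is defined by $T+T^\dagger=1$, where $\dagger$ denotes the adjoint. In type (Ω) there is the further condition that $(Tx,x)$ equal the norm of $x$. So $\mathcal T$ is a coset of the space $\{M-M^\dagger\}$, which is the Siegel radical of the doubled group. Fix $T_0\in\mathcal T$ and put $T(M)=T_0+M-M^\dagger$. In every type, a uniform $M$ gives a uniform element $T(M)$ of $\mathcal T$.

We have $(v,w)\in L_T$ exactly when $T(v-w)=v$. Hence $1[Z\subseteq L_{T(M)}]$ depends only on the restrictions of $M$ and, in formed types, of $M^\dagger$ to a space of dimension at most 3. Consequently, for $\tilde F\in\mathcal E$, the function $M\mapsto\tilde F(L_{T(M)})$ has Fourier support in ranks at most 6.

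**Step 4: restrictions.** For $g\in G$, let
$$\mathcal B_g=\{M:T(M)\in\mathcal T^\circ,\ g\pi(T(M))\in B\}.$$
We show that $\mathcal B_g$ has density $\lesssim\delta$ on every $d$-restriction with $d\le6$.

In a formed type, choose a nondegenerate subspace $Y\supseteq V_1+V_2^\perp$ of dimension $y\le12$. The restriction is a union of cosets of $\operatorname{End}(Y^\perp)$. Each coset maps uniformly onto a set $\{T\in\mathcal T:T|_Y=T_1|_Y\}$, which has at least $|\mathcal T|N^{-y}$ elements.

If this set meets $\mathcal T^\circ$, then $\dim T_1Y=y$. Since $c(T)T=T-1$, the injection $\pi$ maps the intersection into one coset of the pointwise stabiliser of $T_1Y$. By (G2) and (G3), that coset contains $\lesssim\delta|G|N^{-y}$ elements of $g^{-1}B$. This gives the required bound.

In type (SL), put $i=\dim V_1$ and $j=\operatorname{codim}V_2$. The restriction has $q^{(n-i)(n-j)}$ elements. Since $c(T)T=Tc(T)=T-1$, its intersection with $\mathcal T^\circ$ maps into one coset of the stabiliser of $i$ independent vectors and $j$ independent covectors. That coset has at most $q^{(n-i)(n-j)}$ elements, and (G3) again applies.

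**Step 5: removing the Weil phase.** Put $F_g(h)=F(gh)\overline{\Theta(\gamma h)}$. This lies in the coefficient space of $\Theta\overline\Theta=\tau^k$, and
$$\mathbb E_g\|F_g\|^2=\|F\|^2\,\mathbb E_{h\in G}\,\tau(\gamma h)^k\lesssim\|F\|^2.$$
Let $\tilde F_g$ be its extension from Step 2.

For $T\in\mathcal T^\circ$, the element $c(T)$ fixes no nonzero vector, so $|\Theta(c(T))|=1$. Define $\phi_g(M)=\Theta(c(T(M)))$ on $\mathcal B_g$, and $\phi_g=0$ elsewhere. Then
$$\mathbb E\,1_BF=\frac{|\mathcal T|}{|\mathcal T^\circ|}\;\mathbb E_g\,\mathbb E_M\,\phi_g(M)\,\tilde F_g(L_{T(M)}).$$
By Step 3, only $\phi_g^{\le6}$ contributes. Cauchy–Schwarz, (3), (4) and Step 4 finish the proof. ∎

We now move the hypothesis from the set to the function. Put $t_0=10^4$.

**Corollary 8.** *Let $G$ be of any of the five types. Suppose that $F$ has rank at most 3, and that $\|F\|_C\le1$ for every standard coset $C$ of codimension at most $t_0$. Then every $B\subseteq G$ satisfies*
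$$|\mathbb E\,1_BF|\lesssim\mu(B)^{0.99}.$$

*Proof.* Let $\beta=\mu(B)>0$ and $r=\beta^{-1/200}$. We remove pieces of $B$ for as long as the remaining set has density at least $\beta^2$.

Start with a standard coset of codimension at most 2 on which the remaining set has density at least $\beta^2$. Whenever possible, pass to a standard subcoset of relative codimension at most 24 on which the density is more than $r$ times as large. This stops within 400 steps, at a coset $C$ of codimension at most $t_0$.

Remove the part $B'$ of the remaining set that lies in $C$, and let $\eta\ge\beta^2$ be its density in $C$. Proposition 7, applied inside $C$, gives
$$|\mathbb E_C1_{B'}F|\lesssim(r\eta)^{1-1/512}\le\eta\,\beta^{-0.01}.$$
Hence $|\mathbb E_G1_{B'}F|\lesssim\mu(B')\beta^{-0.01}$. Sum over the pieces. The final remainder contributes at most $\beta\|F\|\le\beta$, by Cauchy–Schwarz. ∎

## 5. Fourier weight in ranks one and two

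Let $P=\sum_{\rho\subset\tau}P_\rho$. For every dictator $z$, the function $u_z$ is a coefficient of $\mathbb C[V]\cong\mathbb C[V^*]$, so $Pu_z=u_z$.

**Lemma 9.** *Let $C$ be a standard coset of bounded codimension. There are $\lesssim1$ dictators $z_i$ such that*
$$\Big\|P\Big(u_C-1-\sum_i(u_{z_i}-1)\Big)\Big\|\lesssim1.$$

*Proof.* By translation, assume that $C=K$ is a subgroup. Let the $x_i$ represent the parallel classes of points fixed by $K$, and put $z_i=G_{x_i}$.

Work in the orthogonal complement of the $G$-invariants in $\mathbb C[V]$. Let $\Pi$ and $\Pi_i$ be the projections onto the invariants of $K$ and of $G_{x_i}$. Then $\Pi\Pi_i=\Pi_i$.

Counting orbits gives $\operatorname{tr}\Pi=\sum_i\operatorname{tr}\Pi_i$. In a formed type, both sides equal $(1+s)(|W|-|W_0|)$ by (G1). In type (SL) with codimension $t$, the group $K$ has $2q^t$ orbits on $V$, each $G_{x_i}$ has $q+1$, and both sides equal $2q^t-2$. It follows that
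$$\Big\|\Pi-\sum_i\Pi_i\Big\|_{HS}^2=\sum_{i\ne j}\operatorname{tr}(\Pi_i\Pi_j).$$

The positive semidefinite operator $\mathbb E_g\,g\Pi_ig^{-1}$ commutes with $G$ and has trace $\lesssim1$. By Lemmas 5 and 6(d), its eigenvalues have multiplicity $\gtrsim N$. So its operator norm is $\lesssim1/N$, and
$$\mathbb E_g\operatorname{tr}(g\Pi_ig^{-1}\Pi_j)\lesssim1/N.$$

The integrand is nonnegative and depends only on the orbit of $(gx_i,x_j)$. For $i\ne j$, this is the orbit of $(x_i,x_j)$ with probability $\gtrsim1$, by (G2). Thus $\operatorname{tr}(\Pi_i\Pi_j)\lesssim1/N$. All constituents of $\tau$ have degree at most $N$, so Plancherel proves the lemma. ∎

**Proposition 10.** *Let $B\subseteq G$ have density $\beta>0$, and put $f=1_B/\beta$.*

*(a) If $\rho$ has rank 1 or 2 and $\rho\not\subset\tau$, then $\|P_\rho f\|\lesssim\beta^{-0.01}$.*

*(b) If $B$ has density at most $\theta$ in every dictator, then $\|Pf\|^2\lesssim\beta^{-0.02}\,\theta/\beta$.*

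*Proof.* (a) By Lemmas 5 and 6, every constituent of $\rho$ on a standard subgroup of bounded codimension has degree $\gtrsim\rho(1)$. Lemma 4 gives $\|F\|_C\lesssim\|F\|$ for $F\in\mathcal M_\rho$ and every coset $C$ of such a subgroup. Apply Corollary 8.

(b) Put $F=Pf$, and let $C$ be a standard coset of codimension at most $t_0$. Lemmas 4, 5 and 6 give $\|F-\mathbb E_CF\|_C\lesssim\|F\|$.

For each dictator $z$, we have $\langle F,u_z\rangle=\langle f,u_z\rangle\in[0,\theta/\beta]$. Also $\theta\ge\beta$. By Lemma 9,
$$|\mathbb E_CF|=|\langle F,u_C\rangle|\lesssim\|F\|+\theta/\beta.$$
Corollary 8 now yields
$$\|F\|^2=\langle F,f\rangle\lesssim\beta^{-0.01}\big(\|F\|+\theta/\beta\big),$$
which implies (b). ∎

## 6. Proof of the upper bounds

Put $\kappa=20000q$ in type (SL), and $\kappa=q^{C_0}$ in the formed types. The constants implicit in $\lesssim$ will not depend on $C_0$. We choose $C_0$ large, and then take $n$ large in terms of $C_0$.

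Call a quantity *negligible* if its modulus is $\lesssim N^{-c}$ for an absolute $c>0$. For large $n$, a negligible quantity is smaller than any prescribed fixed power of $1/q$.

Suppose that $A\subseteq G$ is product-free, of density at least $\kappa N^{-1/2}$. Passing to a subset, assume that
$$\kappa N^{-1/2}\le\alpha:=\mu(A)\le2\kappa N^{-1/2}.$$
A contradiction will prove Theorem 1 and Theorem 2(b).

Let $B\subseteq A$ have density $\beta\gtrsim N^{-0.525}$, and put $f=1_B/\beta$. Then $J(f,f,f)=0$. By (2) and Lemma 5, the representations of rank at least 4 contribute at most $N^{-7/8}\beta^{-3/2}$. By Proposition 10(a), those of rank 1 or 2 outside $\tau$ contribute $\lesssim N^{-1/4}\beta^{-0.03}$. Both bounds are negligible. Therefore
$$J(Pf,Pf,Pf)+\sum_{\operatorname{rank}\rho=3}J_\rho(f,f,f)\quad\text{is negligible.} \tag{5}$$
The sum is empty except in types (SU) and (Sp).

Now decompose $A$ greedily. While the remaining set has density $\eta_z>N^{-1/4}$ in some dictator $z$, remove its intersection $A_z$ with $z$. The pieces are disjoint, and no dictator is used twice.

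### Case 1: the remainder has density at least $\alpha/2$

Take $B$ to be the remainder. Proposition 10(b) gives $\|Pf\|^2\lesssim N^{0.26}$. By (2),
$$|J(Pf,Pf,Pf)-1|\lesssim N^{-1/2+0.39}.$$
The rank 3 terms total $\lesssim N^{-3/4}\beta^{-3/2}\lesssim\kappa^{-3/2}$. This contradicts (5).

### Case 2: the pieces have total density at least $\alpha/2$

**Choosing the pieces.** In type (SL), keep only vector dictators or only covector dictators, losing at most half of the mass. Applying the inverse-transpose automorphism if necessary, assume that they are vector dictators.

We have $\sum_{j\ge0}2^{-j/10}<15$. So for some $\theta=2^{-j}>N^{-1/4}$, the pieces with $\theta/2<\eta_z\le\theta$ have total density at least $\alpha\theta^{0.1}/60$. Keep only these pieces.

If one parallel class of sources carries at least a tenth of their mass, keep only that class. Failing that, if one class of targets does, keep only that class and replace $A$ by the product-free set $A^{-1}$. In either event, all retained dictators can be written with a common source $x$. We call this the *star case*. Otherwise keep all the pieces, and call this the *diffuse case*.

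Let $B$ be the union of the retained pieces. Its density satisfies
$$\alpha\theta^{0.1}/600\le\beta\le\alpha, \tag{6}$$
so (5) applies.

Put $\nu_z=\mu(A_z)/\beta$. Let $\varphi_z=1_{A_z}/\eta_z$, regarded as a function on $z$. Then
$$f=\sum_z\nu_zu_z\varphi_z,\qquad\sum_z\nu_z=1,\qquad\nu_z\lesssim\frac{\theta}{N\beta},\qquad\mathbb E_z\varphi_z=1,\qquad\|\varphi_z\|_z^2\le\frac2\theta.$$
Write $Pf=S+R$, where
$$S=\sum_z\nu_zu_z,\qquad R=\sum_z\nu_zP\big(u_z(\varphi_z-1)\big).$$

Distinct dictators with parallel sources are disjoint. Those with nonparallel sources satisfy $\langle u_z,u_{z'}\rangle\lesssim1$, by (G2). The diagonal terms of $\|S\|^2$ sum to $\sum_z\nu_z\eta_z/\beta\le\theta/\beta$. Since $\theta/\beta\ge N^{1/4}/(2\kappa)$, we obtain
$$\|S\|^2\le2\theta/\beta. \tag{7}$$

**The main term.** We claim that
$$J(S,S,S)\ge0.35\ \text{ in type (SL)},\qquad J(S,S,S)\gtrsim1\ \text{ in formed types}. \tag{8}$$

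Draw $z_i=\{g:gx_i=y_i\}$, for $i=1,2,3$, independently with law $\nu$. Then $J(S,S,S)$ is the expectation of the nonnegative quantity
$$J_0=J(u_{z_1},u_{z_2},u_{z_3})=|Gx_3|\Pr_{a\in z_1,\,b\in z_2}(abx_3=y_3).$$

*Diffuse case.* With probability at least $0.7$, we have $x_2\nparallel x_3$, $y_1\nparallel y_3$ and $y_2\nparallel x_1$. Assume that these conditions hold.

Call $v$ *admissible* if $bx_3=v$ and $av=y_3$ for some $b\in z_2$ and $a\in z_1$. For an admissible $v$, each of these two independent events has probability at least $1/|Gx_3|$. So $J_0$ is at least the number of admissible vectors divided by $N$.

In type (SL), every $v\notin\langle x_1,y_2\rangle$ is admissible, so $J_0\ge1/2$.

In a formed type, Witt's theorem shows that $v\notin W_0+\langle x_1,y_2\rangle$ is admissible if it has the same norm as $x_3$, has the same inner products with $W_0$ as $x_3$, and satisfies
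$$(y_2,v)=(x_2,x_3),\qquad(x_1,v)=(y_1,y_3).$$
Since $y_2\nparallel x_1$, fact (G1) provides $\gtrsim N$ such vectors. Hence $J_0\gtrsim1$.

*Star case.* Here $x_1=x_2=x_3=x$. The probability that $y_2\parallel x$ or $y_1\parallel y_3$ is $\lesssim\max_z\nu_z$, which is negligible. Exclude these events.

We have $J_0\ge1$ whenever some $a\in z_1$ sends $y_2$ to $y_3$. In type (SL), such an $a$ always exists. In a formed type, it exists provided that $(x,y_2)=(y_1,y_3)$.

For every nontrivial additive character $\psi$ of $\mathbb F_Q$, Plancherel on $V$ and (6) give
$$|\mathbb E\,\psi((y_1,y_3))|\le N^{1/2}\sum_z\nu_z^2\lesssim\frac{\theta}{N^{1/2}\beta}\lesssim\frac1\kappa.$$
For large $C_0$, the inner product $(y_1,y_3)$ therefore takes each value with probability at least $1/(2Q)$. It is independent of $y_2$. This proves (8).

**Terms involving $R$.** Let $D$ be the least degree of a nontrivial constituent of $\tau|_H$, over all point stabilisers $H$. By (G4), such a constituent is nontrivial on any standard subgroup of bounded codimension in $H$. Lemmas 5 and 6 then give $D\gtrsim N$. In type (SL), we may use the subgroup $\mathrm{SL}_{n-1}(q)$, and [LS] gives $D\ge q^{n-2}-1$.

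Each $\varphi_z-1$ has mean zero. Decompose $\rho\subset\tau$ over the stabiliser of the source of $z$, and apply Plancherel on that stabiliser. Together with Lemma 4 and the triangle inequality, this gives
$$\max_\rho\|\hat R(\rho)\|_{op}\le\Big(\frac2{\theta D}\Big)^{1/2},\qquad\|R\|^2\lesssim\frac1\theta. \tag{9}$$

Expand $J(S+R,S+R,S+R)$. By (2), (6), (7) and (9), the three terms with exactly one $R$ have total modulus at most
$$3\Big(\frac2{\theta D}\Big)^{1/2}\frac{2\theta}\beta\le\frac{5100\,\theta^{0.4}}{\alpha D^{1/2}}. \tag{10}$$
This is at most $0.26$ in type (SL), and is $\lesssim1/\kappa$ in formed types.

Since $R$ has mean zero, the terms with two copies of $R$ are $\lesssim N^{-1/2}\theta^{-1/2}\beta^{-1/2}$. The term with three copies is $\lesssim N^{-1/2}\theta^{-3/2}$. These are negligible, because $\theta>N^{-1/4}$ and $\beta\gtrsim N^{-0.525}$.

**Rank three.** It remains to bound the sum in (5). The trivial estimate $\|P_\rho f\|^2\le1/\beta$ is insufficient, because of the factor $\theta^{0.1}$ in (6). We show that every $\rho$ of rank 3 satisfies
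$$\|P_\rho f\|^2\lesssim1/\alpha. \tag{11}$$

Fix a retained dictator $z$, a coset of a point stabiliser $H$. Choose a standard subgroup $K\le H$ of codimension at most 2. By Lemma 6, each constituent $\sigma$ of $\rho|_H$ restricts to $K$ as a sum of $\lesssim1$ irreducibles of rank 1 or 3.

If rank 3 occurs, then $\sigma(1)\gtrsim N^{3/2}$. Otherwise $\sigma(1)\lesssim N^{1/2}$. Let $\mathcal S$ be the set of constituents of the second kind. It has $\lesssim1$ members. Put $\psi_z=P_{\mathcal S}\varphi_z$. Lemma 4, applied to the complement of $\mathcal S$, gives
$$\|P_\rho(u_z(\varphi_z-\psi_z))\|^2\lesssim1/\theta. \tag{12}$$

Let $K'\le H$ be any standard subgroup of bounded codimension. For $\sigma\in\mathcal S$, every constituent of $\sigma|_{K'}$ has degree $\gtrsim N^{1/2}$, by Lemma 6(b). Applying Lemma 4 to $K'\le H$, we get
$$\|F\|_C\lesssim\|F\|_z \tag{13}$$
for every $F$ in the range of $P_{\mathcal S}$ and every left coset $C\subseteq z$ of $K'$.

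We can therefore apply Corollary 8 inside each coset of $K$ in $z$. Averaging and using concavity gives $|\mathbb E_z1_{A_z}F|\lesssim\eta_z^{0.99}\|F\|_z$. Hence $\|\psi_z\|_z\lesssim\theta^{-0.01}$.

By (G3), a nonempty intersection $z\cap z'$ is a union of left cosets of a standard subgroup of bounded codimension lying in both point stabilisers. By (13), both $\psi_z$ and $\psi_{z'}$ have norm $\lesssim\theta^{-0.01}$ on that intersection. Cauchy–Schwarz gives
$$|\langle u_z\psi_z,u_{z'}\psi_{z'}\rangle|\lesssim\theta^{-0.02}\langle u_z,u_{z'}\rangle.$$
Summing, and using (6) and (7),
$$\Big\|\sum_z\nu_zu_z\psi_z\Big\|^2\lesssim\theta^{-0.02}\|S\|^2\lesssim\theta^{0.88}/\alpha.$$
Together with (12) and $1/\theta\le N^{1/4}\le1/\alpha$, this proves (11).

There are $\lesssim1$ representations of rank 3. By (2) and (11), their total contribution is $\lesssim N^{-3/4}\alpha^{-3/2}\le\kappa^{-3/2}$.

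**Conclusion.** In type (SL), the expression in (5) is at least $0.35-0.26$, up to a negligible error. In a formed type, it has a main term $\gtrsim1$, and all other terms are $\lesssim1/\kappa$ or negligible. For sufficiently large $C_0$ and $n$, both conclusions contradict (5).

Thus $\operatorname{pf}(G)<\kappa N^{-1/2}$. This proves Theorem 1 and Theorem 2(b). ∎

## References

Statement numbers refer to the arXiv version where one is listed.

- [BS] L. Babai and V. T. Sós, *Sidon sets in groups and induced subgraphs of Cayley graphs*, European J. Combin. 6 (1985).
- [Eb] S. Eberhard, *Product mixing in the alternating group*, Discrete Analysis (2016); arXiv:1512.03517.
- [ElKL] D. Ellis, G. Kindler and N. Lifshitz, *An analogue of Bonami's Lemma for functions on spaces of linear maps, and 2-2 Games*, arXiv:2209.04243.
- [EKL] S. Evra, G. Kindler and N. Lifshitz, *Polynomial Bogolyubov for special linear groups via tensor rank*, arXiv:2404.00641.
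- [Ge] P. Gérardin, *Weil representations associated to finite fields*, J. Algebra 46 (1977).
- [Go] W. T. Gowers, *Quasirandom groups*, Combin. Probab. Comput. 17 (2008).
- [GH] S. Gurevich and R. Howe, *Rank and duality in representation theory*, arXiv:2105.11027.
- [GLT1] R. Guralnick, M. Larsen and P. H. Tiep, *Character levels and character bounds*, arXiv:1708.03844.
- [GLT2] R. Guralnick, M. Larsen and P. H. Tiep, *Character levels and character bounds. II*, arXiv:1904.08070.
- [GT] R. Guralnick and P. H. Tiep, *Cross characteristic representations of even characteristic symplectic groups*, Trans. Amer. Math. Soc. 356 (2004).
- [Ke1] K. Kedlaya, *Large product-free subsets of finite groups*, J. Combin. Theory Ser. A 77 (1997).
- [Ke2] K. Kedlaya, *Product-free subsets of groups, then and now*, arXiv:0708.2295.
- [KLM] P. Keevash, N. Lifshitz and D. Minzer, *On the largest product-free subsets of the alternating groups*, arXiv:2205.15191.
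- [KZ] A. Kupavskii and D. Zakharov, *Spread approximations for forbidden intersections problems*, Adv. Math. 445 (2024).
- [LS] V. Landazuri and G. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).
- [LOST] M. Liebeck, E. O'Brien, A. Shalev and P. H. Tiep, *The Ore conjecture*, J. Eur. Math. Soc. 12 (2010), 939–1008.
- [Ng] H. N. Nguyen, *Low-dimensional complex characters of the symplectic and orthogonal groups*, arXiv:0910.4885.
- [Pan] S.-Y. Pan, *On theta ranks of irreducible characters of a finite classical group*, arXiv:2102.09220.
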